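\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\tH}{\widetilde{\mathrm{H}}}
\newcommand{\Voi}{\mathrm{V}}
\DeclareMathOperator{\Dperf}{D_{perf}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Km}{Km}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}

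\begin{document}

\title{The integral Hodge conjecture for products of Kummer surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the integral Hodge conjecture for the product of two projective Kummer surfaces, apart from a countable set of pairs with complex multiplication by a quartic field. With the same exception, six times any integral Hodge class on a product of two abelian surfaces is algebraic. The proof factors a Hodge similitude into steps of prime multiplier, and realizes each step by a functor between twisted K3 surfaces.
\end{abstract}

\maketitle

\section{Introduction}

For a smooth projective complex variety $X$, let $\Voi^n(X)$ be the group of integral Hodge classes in $\rH^{2n}(X,\bZ)$ modulo the classes of algebraic cycles. Following Perry \cite{perry}, we call it the \emph{Voisin group} in degree $n$. The integral Hodge conjecture for $X$ is the vanishing of all of these groups.

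One of the two questions that open \cite{perry} asks which varieties with trivial canonical bundle satisfy this conjecture. Threefolds do \cite{voisin, totaro}. Perry proves a noncommutative analogue for a class of two-dimensional Calabi--Yau (CY2) categories. In dimension four the answer changes: Engel, de Gaay Fortman, and Schreieder \cite{EGFS} showed that the conjecture fails for a very general principally polarized abelian fourfold.

Between these results lie the products of two K3 or abelian surfaces, whose derived categories are tensor products of two CY2 categories. The conjecture does not pass formally from the factors to a product. It can fail for the product of an Enriques surface with an elliptic curve \cite{BO}, or with another Enriques surface \cite{HN}.

\subsection{Products of surfaces}
Write $T(S)$ for the transcendental lattice of a K3 or abelian surface $S$. A pair $(S,S')$ of such surfaces is called \emph{exceptional} if $T(S)_\bQ$ and $T(S')_\bQ$ are isomorphic Hodge structures of rank $4$ whose endomorphism algebra is a CM field of degree $4$. There are countably many exceptional pairs.

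\begin{theorem}
\label{theorem-kummer}
Let $S$ and $S'$ be projective Kummer surfaces which do not form an exceptional pair. Then the integral Hodge conjecture holds for $S \times S'$ in all degrees.
\end{theorem}

The theorem applies, for instance, whenever one of the surfaces has Picard number $17$, the generic value. Since the cohomology of $S\times S'$ is torsion free, it also gives the categorical integral Hodge conjecture for $\Dperf(S\times S')$, by \cite[\S5.2]{perry}.

\begin{corollary}
\label{corollary-products}
Let $X$ be a product of finitely many projective Kummer surfaces, no two of which form an exceptional pair. Then the integral Hodge conjecture holds for cycles of codimension $2$ and for cycles of dimension $2$ on $X$.
\end{corollary}

For closely related surfaces we obtain bounds that do not depend on the degrees of the polarizations or of the isogenies involved. Let $U$ denote the hyperbolic plane.

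\begin{theorem}
\label{theorem-bounds}
Let $(S,S')$ be a pair of surfaces which is not exceptional.
\begin{enumerate}
\item \label{bound-abelian}
If $S$ and $S'$ are abelian surfaces, then $6 \cdot \Voi^n(S\times S')=0$ for all $n$.
\item \label{bound-K3}
Suppose $S$ and $S'$ are K3 surfaces. Assume either that both have Shioda--Inose structures, or that $S$ has Picard number at least $18$ and $T(S)_\bQ$ embeds isometrically in $U^3_\bQ$. Then $2\cdot\Voi^2(S\times S')=0$.
\end{enumerate}
\end{theorem}

These results fall short of a full answer for products of K3 surfaces. They say nothing about Picard number below $17$, where even the rational Hodge conjecture is open in general. We do not settle the exceptional pairs, and we do not know whether the constants in Theorem~\ref{theorem-bounds} are optimal.

\subsection{Similitudes and twisted derived categories}
The rational Hodge conjecture for products of abelian surfaces, and hence of Kummer surfaces, is known \cite{ramon}. For arbitrary projective K3 surfaces, Buskin \cite{buskin} and Huybrechts \cite{huybrechts-motives}, extending work of Mukai \cite{mukai}, proved that rational Hodge isometries are algebraic. They factor an isometry into cyclic ones. Each factor contributes a denominator, so the cycle obtained may represent a large multiple of a primitive integral class.

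We avoid denominators by factoring inside the class of integral maps. The price is that the factors rescale the intersection form. We call a morphism of integral Hodge structures $g\colon T\to T'$ between transcendental lattices a \emph{similitude of multiplier $m$} if its adjoint $g^t$ is also integral and $g^tg=m>0$. Write $T(2)$ for $T$ with its form doubled. With the terminology of \S\ref{section-lattices}, our main technical result is the following.

\begin{theorem}
\label{theorem-similitude}
Let $T$ and $T'$ be transcendental lattices. Assume that one of the following holds:
\begin{enumerate}
\item \label{case-small} $T$ has rank at most $4$, and $T_\bQ$ embeds isometrically in $U^3_\bQ$.
\item \label{case-five} $T$ and $T'$ have rank $5$, and both embed primitively in $U^3$.
\end{enumerate}
Then every similitude $T(2)\to T'(2)$ is induced by an integral algebraic cycle on the product of the associated K3 surfaces.
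\end{theorem}

There is no restriction on complex multiplication in this statement.

We factor the similitude into similitudes of prime multiplier. The intermediate lattices usually do not belong to Kummer surfaces. They can, however, be chosen to belong to \emph{twisted} Kummer surfaces, in such a way that each step or its adjoint comes from an isogeny of prime degree compatible with the Brauer classes. Consecutive steps use different twisted surfaces, and the twisted derived Torelli theorem joins them without introducing a denominator.

The use of chains of twisted equivalences comes from \cite{huybrechts-motives}. Varesco \cite{varesco} combined quotient maps with Buskin's theorem to make rational Hodge similitudes algebraic. The passage from lattices to abelian surfaces is Shioda's \cite{shioda}. What we add is the integral factorization and the realization of its steps.

\subsection{Organization of the paper}
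In \S\ref{section-lattices} we translate the problem into one about similitudes. In \S\ref{section-twisting} we show that a rational map of K3 surfaces, together with a Brauer class, yields an algebraic similitude. Section~\ref{section-prime} treats prime multipliers, and \S\ref{section-factorization} constructs the factorization. The results above are deduced in \S\ref{section-proofs}.

\subsection{Conventions}
Surfaces are smooth and projective over $\bC$. For an even lattice we write $(-,-)$ for the bilinear form and $q(x)=(x,x)/2$ for the quadratic form. The Kummer surface of an abelian surface $A$ is denoted by $\Km(A)$. Functors between derived categories are derived.

\section{Transcendental lattices}
\label{section-lattices}

\subsection{K3 surfaces of large Picard number}

\begin{definition}
A \emph{transcendental lattice} is an even lattice $T$ of signature $(2,t-2)$, where $2\le t\le 5$, together with a line $\bC\sigma\subset T_\bC$ such that $(\sigma,\sigma)=0$, $(\sigma,\bar\sigma)>0$, and $T\cap\sigma^\perp=0$.
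\end{definition}

Setting $T^{2,0}=\bC\sigma$ makes $T_\bQ$ an irreducible Hodge structure of weight $2$. We use the following standard facts.

\begin{theorem}
\label{theorem-facts}
Let $T$ be a transcendental lattice, and let $A$ be an abelian surface.
\begin{enumerate}
\item \label{fact-nikulin}
\textup{(\cite[Theorem 1.14.4]{nikulin}, \cite[\S2]{morrison})}
The lattice $T$ embeds primitively in the K3 lattice and in the Mukai lattice, in each case uniquely up to isometry. There is a K3 surface $X$ with a Hodge isometry $T(X)\cong T$.
\item \label{fact-kummer}
\textup{(\cite[\S\S3--4]{morrison})}
The quotient map $\pi\colon A\dashrightarrow \Km(A)$ induces a Hodge isometry $\pi_*\colon T(A)(2)\to T(\Km(A))$, and $\pi^*\pi_*=2$ on $T(A)$.
\item \label{fact-SI}
\textup{(\cite[Theorem 6.3]{morrison})}
A K3 surface $X$ has a Shioda--Inose structure if and only if $T(X)$ is Hodge isometric to the transcendental lattice of an abelian surface. In that case there is a rational map $\varphi\colon X\dashrightarrow Y$ of degree $2$ to a Kummer surface such that $\varphi_*\colon T(X)(2)\to T(Y)$ is a Hodge isometry.
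\item \label{fact-zarhin}
\textup{(\cite{zarhin}, \cite[Lemma 3.2]{vangeemen})}
The Hodge endomorphisms of $T_\bQ$ form a totally real or CM field $E$, on which taking adjoints is complex conjugation. If $E$ is totally real, then $\dim_E T_\bQ\geq 3$.
\end{enumerate}
\end{theorem}

We call a surface $X$ as in \eqref{fact-nikulin}, with its isometry, an \emph{associated K3 surface} of $T$.

\begin{definition}
A Hodge morphism $g\colon T\to T'$ of transcendental lattices is \emph{algebraic} if, for associated K3 surfaces $X$ and $X'$, there is a cycle in $\CH^2(X\times X')$, with integer coefficients, which acts on $T(X)$ by $g$.
\end{definition}

We will see in Corollary~\ref{corollary-isometry} that this does not depend on the choice of associated surfaces. Composition and transposition of correspondences then show that composites and adjoints of algebraic morphisms are algebraic.

\subsection{Hodge classes on a product}
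Let $S$ and $S'$ be K3 or abelian surfaces. An integral Hodge class $\gamma\in\rH^4(S\times S',\bZ)$ induces a Hodge morphism $g_\gamma\colon T(S)\to T(S')$. Its adjoint is induced by the transpose of $\gamma$, so it is integral too. We call $\gamma$ \emph{even} if its K\"unneth components in $\rH^1\otimes\rH^3$ and $\rH^3\otimes\rH^1$ vanish. This is automatic for K3 surfaces.

\begin{lemma}
\label{lemma-hodge}
Let $\gamma$ be as above.
\begin{enumerate}
\item \label{hodge-zero} If $\gamma$ is even and $g_\gamma=0$, then $\gamma$ is algebraic.
\item \label{hodge-sim} If $T(S)$ has rank at most $5$ and $(S,S')$ is not exceptional, then $g_\gamma$ is zero or a similitude.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{hodge-zero} The components of $\gamma$ in $\rH^0\otimes\rH^4$ and $\rH^4\otimes\rH^0$ are multiples of fiber classes. There are no nonzero Hodge classes in $T(S)_\bQ\otimes \NS(S')_\bQ$ or in $\NS(S)_\bQ\otimes T(S')_\bQ$. So the remaining component lies in $\NS(S)_\bQ\otimes\NS(S')_\bQ$. As N\'eron--Severi groups are primitive in $\rH^2$, it lies in $\NS(S)\otimes\NS(S')$, and is therefore algebraic.

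\eqref{hodge-sim} Suppose $g=g_\gamma\neq0$. By irreducibility, $g$ is an isomorphism over $\bQ$. The endomorphism $g^tg$ is self-adjoint, so it belongs to the maximal totally real subfield of the endomorphism field $E$ of $T(S)_\bQ$. By Theorem~\ref{theorem-facts}\eqref{fact-zarhin} and the bound on the rank, this subfield is $\bQ$ unless the rank is $4$ and $E$ is a quartic CM field. That case has been excluded, so $g^tg=m\in\bQ$. The scalar $m$ preserves $T(S)$ and hence is an integer. It is positive because $m(\sigma,\bar\sigma)=(g\sigma,g\bar\sigma)>0$.
\end{proof}

\section{Twisting a rational map}
\label{section-twisting}

For a K3 surface $S$, a class $B\in\rH^2(S,\bQ)$ determines a Brauer class, which corresponds to $t\mapsto(B,t)$ under the isomorphism $\Br(S)\cong\Hom(T(S),\bQ/\bZ)$. For $\alpha\in\Br(S)$ we put
\[
T(S,\alpha)=\ker\bigl(\alpha\colon T(S)\to\bQ/\bZ\bigr).
\]
All K3 surfaces in this section have Picard number at least $17$, so $T(S,\alpha)$ is a transcendental lattice in our sense.

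\subsection{The action of a twisted kernel}
On each twisted K3 surface $(S,\alpha)$, fix an $\alpha$-twisted vector bundle $G$ of rank $r>0$. On an untwisted surface take $G=\mathcal{O}_S$. For a kernel $E\in\Dperf(S\times S',\alpha^{-1}\boxtimes\alpha')$, the complex
\[
\widetilde E=E\otimes(G\boxtimes G'^{\vee})
\]
is untwisted. Define
\[
\tau(E)=\frac{1}{rr'}\ch_2(\widetilde E)_*\colon T(S)_\bQ\to T(S')_\bQ .
\]
The other components of $\ch(\widetilde E)$ act as zero on $T(S)_\bQ$, since this Hodge structure has no quotient of Tate type. We will also use that multiplication by an algebraic class in $\rH^*(S,\bQ)$ acts on $T(S)_\bQ$ through its term of degree $0$.

\begin{lemma}
\label{lemma-tau}
\begin{enumerate}
\item \label{tau-compose} The convolution of two kernels satisfies $\tau(F\circ E)=\tau(F)\tau(E)$.
\item \label{tau-cycle} If both surfaces are untwisted, then $\tau(E)$ is induced by the integral cycle $-c_2(E)$.
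\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{tau-compose} We work on $S\times S'\times S''$ and omit pullbacks. The complex $M=E\otimes F\otimes G\otimes G''^\vee$ is untwisted. Its pushforward to $S\times S''$ is $\widetilde{F\circ E}$, and
\[
M\otimes G'\otimes G'^\vee\cong\widetilde E\otimes\widetilde F .
\]
By Grothendieck--Riemann--Roch, $\ch(\widetilde{F\circ E})_*$ is the composite of $\ch(\widetilde E)_*$, multiplication by $\td(S')\ch(G'\otimes G'^\vee)^{-1}$, and $\ch(\widetilde F)_*$. The middle operation acts on $T(S')_\bQ$ by $r'^{-2}$. Dividing by $rr''$ gives the formula.

\eqref{tau-cycle} We have $\ch_2(E)=c_1(E)^2/2-c_2(E)$. Since $c_1(E)\in\NS(S)\oplus\NS(S')$, its square acts as zero on $T(S)$.
\end{proof}

Let $\tH(S,B,\bZ)$ be the Mukai lattice of $S$ with the Hodge structure whose $(2,0)$-part is $e^B\rH^{2,0}(S)$. Multiplication by $e^B$ identifies $T(S,\alpha)$ with its transcendental sublattice, where $\alpha$ is the class of $B$. Huybrechts and Stellari \cite{HS1} define a multiplicative twisted Chern character $\ch^B$ with values in $e^B\cdot\bigoplus_i\rH^{i,i}(S,\bQ)$. A kernel $E$ acts on twisted Mukai lattices through $\ch^{-B\boxplus B'}(E)\sqrt{\td}$. We need their Torelli theorem.

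\begin{theorem}[{\cite[Theorem 0.1]{HS2}}]
\label{theorem-HS}
Every Hodge isometry $\tH(S,B,\bZ)\to\tH(S',B',\bZ)$ which preserves the natural orientation of the four positive directions is induced by a Fourier--Mukai equivalence $\Dperf(S,\alpha)\to\Dperf(S',\alpha')$.
\end{theorem}

\begin{corollary}
\label{corollary-isometry}
Every Hodge isometry $h\colon T(S,\alpha)\to T(S',\alpha')$ equals $\tau(E)$ for some kernel $E$. If both surfaces are untwisted, then $h$ is induced by an integral cycle.
\end{corollary}

\begin{proof}
By Theorem~\ref{theorem-facts}\eqref{fact-nikulin}, the isometry $e^{B'}he^{-B}$ extends to the Mukai lattices. Any extension is a Hodge isometry. The same theorem shows that the orthogonal complement of $e^BT(S,\alpha)$ contains a copy of $U$, because the Mukai lattice is the sum of $U$ and the K3 lattice. Acting by $-1$ on this copy of $U$ and by $1$ on its complement reverses the orientation. We may therefore assume that the extension preserves orientation. Let $E$ be the kernel given by Theorem~\ref{theorem-HS}.

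Write $\ch^B(G)=e^Bu$ and $\ch^{-B'}(G'^\vee)=e^{-B'}u'$. Here $u$ and $u'$ are algebraic classes with terms $r$ and $r'$ in degree $0$. By multiplicativity,
\[
\ch^{-B\boxplus B'}(E)=\ch(\widetilde E)\,e^{-B}e^{B'}u^{-1}u'^{-1}.
\]
So the equivalence sends $e^Bt$ to $e^{B'}\tau(E)(t)$ for $t\in T(S,\alpha)$, and $\tau(E)=h$. The last assertion follows from Lemma~\ref{lemma-tau}\eqref{tau-cycle}.
\end{proof}

\subsection{Rational maps}

\begin{proposition}
\label{proposition-twist}
Let $\varphi\colon S\dashrightarrow S'$ be a dominant rational map of K3 surfaces. Let $\alpha'\in\Hom(T(S'),\bQ/\bZ)$, and put $\alpha=\alpha'\circ\varphi_*$. Then
\[
\varphi_*\colon T(S,\alpha)\to T(S',\alpha')
\]
is an algebraic morphism of transcendental lattices.
\end{proposition}

\begin{proof}
Resolve $\varphi$ by a birational morphism $b\colon Z\to S$ and a morphism $c\colon Z\to S'$, with $Z$ smooth. Choose $B'$ representing $\alpha'$. By the projection formula, $B=b_*c^*B'$ represents $\alpha$. The difference $c^*B'-b^*B$ is a rational combination of exceptional curves, so $b^*\alpha=c^*\alpha'$ in $\Br(Z)$.

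Hence there is a line bundle $L$ on $Z$ twisted by $b^*\alpha^{-1}\cdot c^*\alpha'$. Let $E=(b,c)_*L$. Then $\widetilde E$ is the pushforward of an untwisted bundle of rank $rr'$ on $Z$. Thus $\ch_2(\widetilde E)$ is $rr'$ times the class of the graph of $\varphi$, and $\tau(E)=\varphi_*$.

Let $X$ and $X'$ be K3 surfaces associated with $T(S,\alpha)$ and $T(S',\alpha')$. Corollary~\ref{corollary-isometry} gives kernels inducing the isometries $T(X)\to T(S,\alpha)$ and $T(S',\alpha')\to T(X')$. Convolve them with $E$ to get an untwisted kernel on $X\times X'$. By Lemma~\ref{lemma-tau}, minus its second Chern class is the required cycle.
\end{proof}

\section{Similitudes of prime multiplier}
\label{section-prime}

Fix a prime $p$. The case $p=2$ is allowed.

\subsection{Pairs of lattices}

\begin{definition}
A \emph{$p$-pair} consists of full lattices $L\subset L'\subset p^{-1}L$ in a nondegenerate rational quadratic space, such that $q$ is integral on $L$ and $pq$ is integral on $L'$. We always equip $L$ with the form $q$ and $L'$ with the form $pq$. The pair is \emph{unimodular} if both of these even lattices are unimodular.

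A \emph{primitive embedding} of $(L,L')$ in a $p$-pair $(\Lambda,\Lambda')$ is an isometric embedding $L_\bQ\subset\Lambda_\bQ$ such that $L=L_\bQ\cap\Lambda$ and $L'=L_\bQ\cap\Lambda'$.
\end{definition}

A similitude of multiplier $p$ is the inclusion map of a $p$-pair. Its adjoint is the inclusion map of the pair $(L',p^{-1}L)$, with forms $pq$ and $p^2q$. Here $p^{-1}L$ is identified isometrically with $L$ by multiplication by $p$.

If $u,v$ is a standard basis of $U$, then $(\bZ u+\bZ v,\ \bZ p^{-1}u+\bZ v)$ is a unimodular $p$-pair. We call it the \emph{hyperbolic pair}.

\begin{lemma}
\label{lemma-embedding}
A $p$-pair of rank $n$ embeds primitively in the orthogonal sum of $n$ hyperbolic pairs.
\end{lemma}

\begin{proof}
Choose a basis $e_1,\dots,e_n$ of $L$ and numbers $a_i\in\{0,1\}$ such that the vectors $p^{-a_i}e_i$ form a basis of $L'$. Let $u_i,v_i$ be standard bases of the summands of $\Lambda=U^n$, and set
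\[
\Lambda'=\bigoplus_i\bigl(\bZ p^{-a_i}u_i\oplus\bZ p^{a_i-1}v_i\bigr).
\]
Then $(\Lambda,\Lambda')$ is a sum of hyperbolic pairs. The formula
\[
e_i\mapsto u_i+q(e_i)v_i+\sum_{k<i}(e_i,e_k)v_k
\]
defines an isometric embedding $L\to\Lambda$. Since $pq$ is integral on $L'$, the number $q(e_i)$ is divisible by $p$ when $a_i=1$, and $(e_i,e_k)$ is divisible by $p$ when $a_i=a_k=1$. It follows that $L'$ maps into $\Lambda'$. Projection to the span of the $u_i$ shows that both embeddings are primitive.
\end{proof}

\subsection{Abelian surfaces}

\begin{lemma}
\label{lemma-isogeny}
Let $T$ be a transcendental lattice, and let $H$ be an even unimodular lattice of signature $(3,3)$ with an isometric embedding $T_\bQ\subset H_\bQ$. Give $H$ the Hodge structure with $H^{2,0}=T^{2,0}$.
\begin{enumerate}
\item \label{isogeny-A} There is an abelian surface $A$ with a Hodge isometry $\rH^2(A,\bZ)\cong H$. It identifies $T(A)$ with $T_\bQ\cap H$.
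\item \label{isogeny-f} If $(H,H')$ is a unimodular $p$-pair, then $A$ can be chosen together with an isogeny $f\colon A\to A'$ and a Hodge isometry $\rH^2(A',\bZ)\cong H'$ such that $f_*$ is the inclusion $H\subset H'$.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{isogeny-A} We recall the construction from \cite{shioda}. Let $\Gamma=\bZ^4$, with basis $e_1,\dots,e_4$. The wedge product makes $\wedge^2\Gamma$ isometric to $U^3$. Choose any isometry $H\cong\wedge^2\Gamma$.

The period $\sigma$ is isotropic, hence decomposable, so it defines a plane $P\subset\Gamma_\bC$. The inequality $(\sigma,\bar\sigma)>0$ says that $\Gamma_\bC=P\oplus\bar P$ and that the complex structure with antiholomorphic tangent space $P$ induces the standard orientation. For the torus $A=\Gamma_\bR/\Gamma$, Poincar\'e duality gives a Hodge isometry $\wedge^2\Gamma\cong\rH^2(A,\bZ)$. The orthogonal complement of $T_\bQ$ consists of Hodge classes and contains a class of positive square. So $A$ is projective, and $T(A)=T_\bQ\cap H$.

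\eqref{isogeny-f} Comparing discriminants gives $[H':H]=p^3$. Thus $W=pH'/pH$ is a three-dimensional subspace of $H/pH$, and $q$ vanishes on it modulo $p$. By the Klein correspondence, such subspaces of $\wedge^2(\Gamma/p)$ form two families. They are the spaces $e\wedge(\Gamma/p)$ with $e\ne0$, and the exterior squares of hyperplanes.

The isometry which exchanges $e_1\wedge e_2$ with $e_3\wedge e_4$ and fixes the other four basis vectors interchanges the two families. So we may choose $H\cong\wedge^2\Gamma$ such that $W=e\wedge(\Gamma/p)$ for some $e\in\Gamma\setminus p\Gamma$.

Put $\Gamma'=\Gamma+\bZ p^{-1}e$ and $A'=\Gamma_\bR/\Gamma'$. Then $\wedge^2\Gamma'=H'$. The intersection form of $A'$ is $p$ times that of $A$, because $[\Gamma':\Gamma]=p$. The projection $f\colon A\to A'$ has the required properties.
\end{proof}

We next produce a Brauer class from an embedding in a lattice of rank $8$. Let $\Lambda$ be an even unimodular lattice of signature $(4,4)$, and let $T\subset\Lambda$ be a primitively embedded transcendental lattice. Suppose that $T_\bQ$ embeds isometrically in $U_\bQ^3$. By Witt's theorem, $T^\perp$ contains a primitive isotropic vector $v$. Then
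\[
H_v=(v^\perp\cap\Lambda)/\bZ v
\]
is even unimodular of signature $(3,3)$, and $T_\bQ$ embeds isometrically in $(H_v)_\bQ$. An element $t\in T_\bQ$ lies in $H_v$ precisely when $t+sv\in\Lambda$ for some $s\in\bQ$, and $s$ is then unique modulo $\bZ$. We obtain a homomorphism
\begin{equation}
\label{equation-alpha}
\alpha_v\colon T_\bQ\cap H_v\to\bQ/\bZ,\quad t\mapsto s,
\qquad\text{with}\quad \ker(\alpha_v)=T .
\end{equation}

\begin{proposition}
\label{proposition-prime}
Let $(T,T')$ be a $p$-pair of transcendental lattices with the same period line, such that $T_\bQ$ embeds isometrically in $U^3_\bQ$. Suppose the pair embeds primitively in a unimodular $p$-pair $(\Lambda,\Lambda')$ of signature $(4,4)$. Then the inclusion $T(2)\to T'(2)$ is algebraic.
\end{proposition}

\begin{proof}
Choose a primitive isotropic vector $v\in T^\perp\subset\Lambda$. Either $v$ is primitive in $\Lambda'$, or $v/p\in\Lambda'$. In the second case, replace the two pairs by $(T',p^{-1}T)$ and $(\Lambda',p^{-1}\Lambda)$, and replace $v$ by $v/p$. This replaces the inclusion by its adjoint, which does not affect algebraicity. The hypotheses persist because $U(p)_\bQ\cong U_\bQ$. So we may assume that $v$ is primitive in both lattices.

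Apply the construction above to $\Lambda$ and to $\Lambda'$. It gives a unimodular $p$-pair $(H,H')$ of signature $(3,3)$, and homomorphisms
\[
\alpha\colon T_\bQ\cap H\to\bQ/\bZ,\qquad \alpha'\colon T_\bQ\cap H'\to\bQ/\bZ
\]
with kernels $T$ and $T'$. Both are defined using the same vector $v$, and $\Lambda\subset\Lambda'$. Hence $\alpha$ is the restriction of $\alpha'$.

Let $f\colon A\to A'$ be the isogeny of Lemma~\ref{lemma-isogeny}. It commutes with $-1$, so it induces a dominant rational map $\varphi\colon\Km(A)\dashrightarrow\Km(A')$. By Theorem~\ref{theorem-facts}\eqref{fact-kummer}, $\varphi_*$ is the inclusion
\[
(T_\bQ\cap H)(2)\to(T_\bQ\cap H')(2).
\]
Regard $\alpha$ and $\alpha'$ as Brauer classes on the two Kummer surfaces. Then $\alpha=\alpha'\circ\varphi_*$, and the twisted transcendental lattices are $T(2)$ and $T'(2)$. Now apply Proposition~\ref{proposition-twist}.
\end{proof}

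\section{Factorization of similitudes}
\label{section-factorization}

Let $g\colon T\to T'$ be a similitude of multiplier $m$. Use $g$ to identify the two rational vector spaces, and let $q$ and $(-,-)$ denote the forms of $T$. The quadratic form of $T'$ is then $mq$. The integrality of $g$ and $g^t$ becomes
\begin{equation}
\label{equation-sandwich}
T\subset T'\subset m^{-1}T .
\end{equation}

\begin{proposition}
\label{proposition-chain}
Assume that $T$ has rank at most $4$, or that $T$ and $T'$ have rank $5$ and embed primitively in $U^3$. Then there are lattices $T_j\subset T_\bQ$, indexed by the positive divisors $j$ of $m$, with the following properties:
\begin{enumerate}
\item $T_1=T$ and $T_m=T'$, and $jq$ is integral on $T_j$.
\item If $p$ is prime and $jp$ divides $m$, then $(T_j,T_{jp})$, with forms $jq$ and $jpq$, is a $p$-pair. It embeds primitively in the sum of four hyperbolic pairs.
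\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1. Rank at most four.}
Put $M_j=T+(m/j)T'$. By \eqref{equation-sandwich} we have $M_1=T$ and $M_m=T'$, and clearly $M_j\subset M_{jp}\subset p^{-1}M_j$. For $y\in T$ and $z\in T'$,
\[
jq\bigl(y+(m/j)z\bigr)=jq(y)+m(y,z)+(m/j)\,mq(z).
\]
This is an integer, because $y$ and $z$ both lie in $T'$. So $(M_j,M_{jp})$ is a $p$-pair, whatever the rank. If the rank is at most $4$, take $T_j=M_j$ and apply Lemma~\ref{lemma-embedding}.

From now on the rank is $5$. We will enlarge the lattices $M_j$ so that each consecutive pair has a hyperbolic pair as an orthogonal summand.

\medskip
\emph{Step 2. An isotropic line adapted to both lattices.}
Primitive vectors of a given square in $U^3$ are equivalent under isometries. So each of $T$ and $T'$, with its own form, is isometric to $U^2\oplus\langle-2d\rangle$ for some $d>0$. In particular, the discriminant group $T'^\vee/T'$ is cyclic.

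Let $\Pi\subset U^2\subset T$ be spanned by one isotropic basis vector from each copy of $U$. Every primitive $x\in\Pi$ satisfies $q(x)=0$ and $(x,T)=\bZ$. Consider the rank two lattices
\[
\Pi_\bQ\cap T'\subset\Pi_\bQ\cap T'^\vee .
\]
Their quotient injects into $T'^\vee/T'$, so it is cyclic. By the theorem on elementary divisors, some $x'\in\Pi_\bQ\cap T'$ is primitive in $T'^\vee$.

Let $x=ax'$, with $a>0$, be a generator of $\bQ x'\cap T$. By \eqref{equation-sandwich}, $a$ is an integer dividing $m$. We have
\begin{equation}
\label{equation-x}
q(x)=0,\qquad (x,T)=\bZ,\qquad m(x/a,T')=\bZ .
\end{equation}

\medskip
\emph{Step 3. The lattices $T_j$.}
Write $d_j=\gcd(a,j)$, and set
\[
x_j=x/d_j,\qquad T_j=M_j+\bZ x_j .
\]
Then $T_1=T$ and $T_m=T'$. The vector $x_{jp}$ equals $x_j$ or $x_j/p$, so $T_j\subset T_{jp}\subset p^{-1}T_j$. From \eqref{equation-x} we get
\begin{equation}
\label{equation-unit}
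j(x_j,T_j)=j(x_j,T)+m(x_j,T')=(j/d_j)\bZ+(a/d_j)\bZ=\bZ .
\end{equation}
Since $x_j$ is isotropic and $jq$ is integral on $M_j$, this shows that $jq$ is integral on $T_j$. Thus $(T_j,T_{jp})$ is a $p$-pair.

\medskip
\emph{Step 4. A common hyperbolic summand.}
Suppose first that $x_{jp}=x_j/p$. By \eqref{equation-unit} there is $y\in T_j$ with $j(x_j,y)=1$. Replacing $y$ by $y-jq(y)x_j$, we may assume $q(y)=0$. Then $x_j,y$ is a standard basis of a copy of $U$ in $T_j$, and $x_j/p,y$ is a standard basis of a copy of $U$ in $T_{jp}$.

Suppose next that $x_{jp}=x_j$. In the same way, choose an isotropic $y\in T_{jp}$ with $jp(x_j,y)=1$. Then $x_j,py$ is a standard basis of a copy of $U$ in $T_j$, and $x_j,y$ is one in $T_{jp}$.

In either case the two copies of $U$ span the same rational plane and form a hyperbolic pair. A unimodular sublattice is an orthogonal direct summand. Therefore $(T_j,T_{jp})$ is the sum of a hyperbolic pair and a $p$-pair of rank $3$. Lemma~\ref{lemma-embedding} embeds the latter in the sum of three hyperbolic pairs.
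\end{proof}

\section{Proofs of the main results}
\label{section-proofs}

\begin{proof}[Proof of Theorem~\ref{theorem-similitude}]
Doubling both forms does not change adjoints. So a similitude $T(2)\to T'(2)$ is the same as a similitude $g\colon T\to T'$, say of multiplier $m$. Choose a chain of divisors
\[
1=j_0\mid j_1\mid\dots\mid j_k=m
\]
with prime successive quotients. Proposition~\ref{proposition-chain} factors $g$ through the lattices $T_{j_i}$. With the form $j_iq$ and the period line of $T$, each of these is a transcendental lattice. Each embeds rationally in $U_\bQ^3$, because $U(j)_\bQ\cong U_\bQ$. By Proposition~\ref{proposition-prime}, every inclusion $T_{j_i}(2)\to T_{j_{i+1}}(2)$ is algebraic. Hence so is their composite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem-kummer}]
Write $S=\Km(A)$ and $S'=\Km(A')$. Integral Hodge classes in $\rH^2$ and $\rH^6$ of $S\times S'$ are algebraic, by the K\"unneth formula and the Lefschetz $(1,1)$ theorem.

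Let $\gamma\in\rH^4(S\times S',\bZ)$ be a Hodge class. By Lemma~\ref{lemma-hodge}\eqref{hodge-sim}, the map $g_\gamma\colon T(A)(2)\to T(A')(2)$ is zero or a similitude. Both $T(A)$ and $T(A')$ are primitive sublattices of $U^3$. So Theorem~\ref{theorem-similitude} gives an integral cycle $Z$ with $g_{[Z]}=g_\gamma$. By Lemma~\ref{lemma-hodge}\eqref{hodge-zero}, the class $\gamma-[Z]$ is algebraic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corollary-products}]
The factors have no odd cohomology. So each K\"unneth component of a Hodge class in $\rH^4(X,\bZ)$ is pulled back from a Hodge class on a product of at most two factors. Dually, each component of a Hodge class in $\rH_4(X,\bZ)$ is pushed forward from such a product. Theorem~\ref{theorem-kummer} applies in both cases.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem-bounds}]
\eqref{bound-abelian} Write $A=S$ and $A'=S'$. It suffices to treat one K\"unneth component at a time. Components involving $\rH^0$ or $\rH^4$ of a factor are algebraic, and so are Hodge classes in $\rH^2(A\times A',\bZ)$. Three cases remain, up to exchanging the factors.

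First let $\gamma\in\rH^2(A,\bZ)\otimes\rH^2(A',\bZ)$ be a Hodge class. By Lemma~\ref{lemma-hodge}\eqref{hodge-sim} and Theorem~\ref{theorem-similitude}, the map $g_\gamma\colon T(A)(2)\to T(A')(2)$ is induced by a cycle on $\Km(A)\times\Km(A')$. Compose this cycle with the correspondences $\pi_*$ and $\pi'^*$. The result is a cycle $Z$ on $A\times A'$. Its class is even, since K3 surfaces have no odd cohomology. By Theorem~\ref{theorem-facts}\eqref{fact-kummer}, $g_{[Z]}=2g_\gamma$. Hence $2\gamma$ is algebraic by Lemma~\ref{lemma-hodge}\eqref{hodge-zero}.

Next, a Hodge class in $\rH^3(A,\bZ)\otimes\rH^1(A',\bZ)$ acts on $\rH^1(A,\bZ)$ as $f^*$ for a homomorphism $f\colon A'\to A$. Let $\gamma_i\in\rH^{4-i}(A,\bZ)\otimes\rH^i(A',\bZ)$ be the K\"unneth components of the graph of $f$, so that the given class is $\gamma_1$. The graph of $nf$ has class $\Gamma_n=\sum_i n^i\gamma_i$. We compute
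\[
6\Gamma_1-2\Gamma_{-1}-\Gamma_2=3\gamma_0+6\gamma_1-12\gamma_4 .
\]
Since $\gamma_0$ and $\gamma_4$ are algebraic, so is $6\gamma_1$.

Finally, by Poincar\'e duality a Hodge class in $\rH^3(A,\bZ)\otimes\rH^3(A',\bZ)$ lies in $\rH_1(A,\bZ)\otimes\rH_1(A',\bZ)$. It is the image of the identity tensor in $\rH_1(A,\bZ)\otimes\rH_1(\widehat A,\bZ)$ under $\mathrm{id}\times f$, for a homomorphism $f\colon\widehat A\to A'$. The identity tensor is Poincar\'e dual to $\pm c_1(\mathcal P)^3/3!$, where $\mathcal P$ is the Poincar\'e bundle. So six times the given class is algebraic.

\eqref{bound-K3} Let $\gamma\in\rH^4(S\times S',\bZ)$ be a Hodge class. Put $T=T(S)$ and $T'=T(S')$. By Lemma~\ref{lemma-hodge}, we may assume that $g=g_\gamma$ is a similitude, and it suffices to show that $2g$ is algebraic. The hypotheses of Theorem~\ref{theorem-similitude} hold, and $T'_\bQ$ also embeds in $U^3_\bQ$.

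We claim that the identity map $\iota\colon T\to T(2)$ is algebraic. There are an abelian surface $A$ and a homomorphism $\alpha\colon T(A)\to\bQ/\bZ$ with kernel Hodge isometric to $T$. If $S$ has a Shioda--Inose structure, we may take $\alpha=0$. Otherwise $T$ has rank at most $4$, so it embeds primitively in $U^4$ by the formula in the proof of Lemma~\ref{lemma-embedding}. Then \eqref{equation-alpha} and Lemma~\ref{lemma-isogeny}\eqref{isogeny-A} provide $A$ and $\alpha$.

Let $X$ be a K3 surface associated with $T(A)$, and let $\varphi\colon X\dashrightarrow Y$ be the map of Theorem~\ref{theorem-facts}\eqref{fact-SI}. Regard $\alpha$ as a Brauer class on $Y$ through the bijection $\varphi_*$. Proposition~\ref{proposition-twist} then proves the claim. In the same way, the identity map $\iota'\colon T'\to T'(2)$ is algebraic.

The adjoint of $\iota'$ is multiplication by $2$. Therefore $2g$ is the composite
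\[
T\xrightarrow{\ \iota\ }T(2)\xrightarrow{\ g\ }T'(2)\xrightarrow{\ \iota'^t\ }T' .
\]
The middle map is algebraic by Theorem~\ref{theorem-similitude}, so $2g$ is algebraic.
\end{proof}

\begin{remark}
For an exceptional pair of Kummer surfaces, the proof of Theorem~\ref{theorem-kummer} still shows that $\gamma$ is algebraic whenever $g_\gamma$ is a sum of similitudes. It gives no information on other classes.
\end{remark}

\end{document}
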